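# Master fields on closed surfaces for all classical groups and general plaquette actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We complete the proof of Singer's conjecture, in the form stated by Dahlqvist and Lemoine: for every series of classical groups, Yang–Mills Wilson loops on a closed orientable surface have a deterministic large-$N$ limit. We prove the same on every non-orientable closed surface except the projective plane. In non-positive Euler characteristic the limit is the planar master field of the universal cover, and this is not special to the heat kernel. It holds for the Wilson action at every coupling, which proves the two-dimensional Eguchi–Kawai reduction. In negative Euler characteristic we obtain an error of order $1/N$, uniformly over all central actions. The proof bounds the terms of a state sum by powers of dimensions whose exponents are given by the Gauss–Bonnet formula.

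## 1. Introduction

The Yang–Mills holonomy process [Lév10] attaches a random $N\times N$ matrix $H_\ell$ to each rectifiable loop $\ell$ of a surface. Following Singer [Sin95], one expects the normalized traces of these matrices to become deterministic as $N\to\infty$. The limit is called the master field. Dahlqvist and Lemoine stated this as a conjecture for all classical groups and all closed orientable surfaces. They also predicted that in higher genus the limit is obtained by lifting loops to the universal cover [DL25, Conjectures 1.1 and 1.3].

The known proofs on closed surfaces use the Makeenko–Migdal equations, which are specific to the heat-kernel action. The predicted answer, however, makes sense for any action. This leads to the question studied here: *is the master field always the planar master field of the universal cover, whatever the action, the group and the orientability?*

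We approach it through state sums. Lemoine and Nohra [LN26] prove universality of continuum limits, for a fixed group, by separating the action from the topology in a sum over representations and then dominating that sum. We apply their principle to the limit $N\to\infty$. What is needed is a domination that is uniform in the group, and it comes from the curvature of the surface.

### 1.1. Main results

Let $G\subset \mathrm U(N)$ be one of $\mathrm U(N)$, $\mathrm{SU}(N)$, $\mathrm{SO}(N)$, $\mathrm{Sp}(N/2)$, and write $\operatorname{tr}=\operatorname{Tr}/N$. Its Lie algebra carries the inner product $\gamma N\operatorname{Tr}(A^*B)$, with $\gamma=1$ in the first two cases and $\gamma=\frac12$ in the others. An irreducible representation $\lambda\in\widehat G$ has dimension $d_\lambda$, character $\chi_\lambda$ and Casimir eigenvalue $c(\lambda)$. For a central function $Q$ we put $a_Q(\lambda)=d_\lambda^{-1}\int_G Q\overline{\chi_\lambda}$. The heat kernel $p_t$ has coefficients $e^{-tc(\lambda)/2}$.

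Throughout, $\Sigma$ is a closed connected surface. If $\chi(\Sigma)\le0$, its universal cover $\widetilde\Sigma$ is a plane. A Riemannian metric on $\Sigma$ gives this plane an area measure, and hence a planar master field $\Phi_{\widetilde\Sigma}$ [Lév17].

**Theorem 1.1 (Master field).** *Let $\Sigma$ be a closed connected Riemannian surface other than the projective plane, and let $G$ run through one of the four series. For every rectifiable loop $\ell$, under the Yang–Mills measure, $\operatorname{tr}H_\ell$ converges in $L^2$ to a constant $\Phi_\Sigma(\ell)$ that does not depend on the series. If $\chi(\Sigma)\le0$, then*
$$
\Phi_\Sigma(\ell)=\begin{cases}\Phi_{\widetilde\Sigma}(\tilde\ell)&\text{if $\ell$ lifts to a loop $\tilde\ell$ of $\widetilde\Sigma$},\\0&\text{otherwise.}\end{cases}
$$

We now turn to general actions, assuming $\chi(\Sigma)\le0$. Let $\mathbb G$ be a topological map on $\Sigma$, that is, a finite embedded graph whose faces are discs. Choose one point in each face. We call these points *pins*, and we index the faces by the set $P$ of pins. Orient each face, coherently if $\Sigma$ is orientable.

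Given edge variables $U_e\in G$, let $H_\ell$ be the holonomy of a loop $\ell$ of $\mathbb G$, and let $x_u$ be the holonomy around the face $u$. For central continuous probability densities $Q_u$, the lattice gauge measure is
$$
\mathbb P(dU)=\frac1Z\prod_{u\in P}Q_u(x_u)\,dU .
$$
We write $a_u=a_{Q_u}$. The *Wilson weight* with coupling $\beta\ge0$ is proportional to $\exp(\gamma\beta N\operatorname{Re}\operatorname{Tr}x)$.

Let $\nu=(\nu_u)_{u\in P}$ be probability measures on the unit circle. For a loop $\ell$ of $\Sigma\setminus P$ we define a number $\tau_\nu(\ell)$.

- If $\ell$ is not contractible in $\Sigma$, then $\tau_\nu(\ell)=0$.
- Otherwise, take a disc $D\subset\widetilde\Sigma$ containing a lift $\tilde\ell$. The fundamental group of $D$ minus the lifted pins is freely generated by lassos with disjoint simple tails, one around each lifted pin. Replace these lassos by freely independent unitaries, of law $\nu_u$ for a lift of $u$. Then $\tau_\nu(\ell)$ is the trace of the word $\tilde\ell$.

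This does not depend on the choices, because the braid move $(x,y)\mapsto(y,y^{-1}xy)$ preserves freeness and the law attached to each pin; see [CDG17]. The number $\tau_\nu(\ell)$ is a polynomial in the moments of $\nu$, of modulus at most one.

We call a sequence of weights $Q=Q^{(N)}$ *regular* if:

- **(A1)** $a_Q(\lambda)\ge0$ for every $\lambda$;
- **(A2)** for every $n$ there is $\delta>0$ such that $\operatorname{tr}x^n$ has variance $O(N^{-\delta})$ under $Q(x)dx$;
- **(A3)** for all $s>0$ and $M\ge0$, $\ \limsup_{N}\sum_{\lambda}(1+c(\lambda))^M a_Q(\lambda)^s<\infty$.

The last condition is a large-$N$ counterpart of the summability hypothesis of [LN26].

**Theorem 1.2 (General actions).** *Let $\chi(\Sigma)\le0$. Suppose that for each $u$, the empirical spectral measure of a matrix with density $Q_u$ converges in probability to $\nu_u$. Suppose also that either*

1. *$\chi(\Sigma)<0$ and $G\ne\mathrm U(N)$, or*
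2. *every $Q_u$ is regular.*

*Then $Z>0$ for large $N$, and $\operatorname{tr}H_\ell\to\tau_\nu(\ell)$ in $L^2$ for every loop $\ell$ of $\mathbb G$. The heat kernel at any time $t>0$ and the Wilson weight at any coupling $\beta\ge0$ are regular and have a limiting spectral measure.*

The torus with a single face gives the model of Eguchi and Kawai [EK82].

**Corollary 1.3 (Eguchi–Kawai reduction).** *Let $\beta\ge0$, and let $(U_1,U_2)\in G^2$ have density proportional to $\exp(\gamma\beta N\operatorname{Re}\operatorname{Tr}U_1U_2U_1^{-1}U_2^{-1})$. Read a word $w$ as a path in $\mathbb Z^2$. If the path is open, then $\operatorname{tr}w(U_1,U_2)\to0$ in $L^2$. If it is closed, then $\operatorname{tr}w(U_1,U_2)$ converges in $L^2$ to the large-$N$ limit of the corresponding Wilson loop on $\mathbb Z^2$, with the same coupling and free boundary conditions.*

We do not treat the projective plane, or general actions on the sphere.

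### 1.2. The state-sum bound and the role of curvature

For $\chi(\Sigma)\le0$, these results follow from an estimate at finite $N$. It says that every Wilson loop is close to a universal function of the spectra of the plaquettes. Let $\hat\nu_u$ be the empirical spectral measure of $x_u$, and put
$$
\Delta_\ell=\operatorname{Tr}H_\ell-N\tau_{\hat\nu}(\ell).
$$

**Theorem 1.4 (Uniform estimate).** *Fix $\mathbb G$, a loop $\ell$ of $\mathbb G$ and an integer $k\ge1$.*

1. *If $\chi(\Sigma)<0$, there is $C=C(\mathbb G,\ell,k)$ such that $\mathbb E|\Delta_\ell|^{2k}\le C$ for every $N$, each of the four groups and all weights with $Z>0$.*
2. *If $\chi(\Sigma)=0$ and the weights are regular, then $\mathbb E|\Delta_\ell|^{2k}=O(N^\varepsilon)$ for every $\varepsilon>0$.*

The first bound is of optimal order, since a Haar matrix has $\mathbb E|\operatorname{Tr}U|^2=1$. It applies in particular to the Markovian holonomy fields built from Lévy processes in [Lév10].

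Here is the mechanism. Give $\Sigma$ a metric of constant curvature and consider observables carried by geodesic polygons. Their integrals are sums over labellings $\Lambda$ of the complementary cells $f$ by representations. Each term is a product of contractions at the vertices. Cutting a vertex along a line gives a Cauchy–Schwarz bound for its contraction. Averaging over the direction of the line bounds the whole term, up to multiplicities, by
$$
\prod_f d_{\Lambda_f}^{\,1-\frac1{2\pi}\sum(\text{exterior angles of }f)}=\prod_f d_{\Lambda_f}^{\,\frac1{2\pi}\int_f\text{curvature}} .
$$
The action does not appear. On a hyperbolic surface all exponents are negative, and the sum over $\Lambda$ stays bounded as $N\to\infty$. On a flat surface the exponents vanish, and (A3) supplies the decay.

### 1.3. Relation with previous results

The planar master field was constructed in [Xu97, AS12, Lév17], and extended to Lévy processes in [CDG17]. For the heat kernel on closed surfaces, the following cases of Theorem 1.1 were known:

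- the sphere for $\mathrm U(N)$, by Dahlqvist and Norris [DN20] (see also Hall [Hal18]);
- the torus for all classical groups, by Dahlqvist and Lemoine [DL25];
- orientable surfaces of genus at least two for $\mathrm U(N)$ and $\mathrm{SU}(N)$, by Dahlqvist [Dah26].

Restricted classes of loops in higher genus were treated for all classical groups in [DL23]. To our knowledge the remaining cases of Theorem 1.1 are new, as is the extension to other actions.

The closest work is [Dah26]. It builds on Magee's theorem [Mag25] that expected traces of nontrivial elements are bounded under the Atiyah–Bott–Goldman measure. Both papers truncate the sum over representations and study the remaining terms by Schur–Weyl duality and Dehn's algorithm. Our geodesics play the part of their shortest words, but we need neither truncation nor Schur–Weyl duality.

The reduction of [EK82] was derived assuming factorization and unbroken centre symmetry. The second assumption is expected to fail at weak coupling in dimension three and higher [BHN82]. Rigorous large-$N$ limits at small $\beta$ are given in [CGM09, Cha19]. We know of no earlier proof in dimension two that covers every coupling.

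State sums for Wilson loops go back to Witten [Wit91]. Lévy [Lév26] computed them for $\mathrm U(N)$, and their use for general central actions is taken from [LN26]. At a simple crossing, our cut estimate is the classical unitarity bound for $6j$-symbols, which holds in both channels. The new ingredients are the averaging over directions and the treatment of corners.

### 1.4. Geometric input and proof strategy

A loop of $\Sigma\setminus P$ need not be homotopic to a geodesic. When it is pulled tight, it catches on pins and winds around them. At each such corner we subtract from the winding factor $x_u^n$ its normalized trace. The subtracted term releases the loop from the pin and gives a shorter polygon. The remaining term has traceless matrices at its corners, and these cost only a constant in the state sum.

Section 2 collects preliminaries, and Section 3 proves the state-sum bound. Section 4 derives the main results for $\chi(\Sigma)\le0$. Section 5 treats the sphere by adapting the method of [DN20, Hal18]. Section 6 proves the reduction to polygons.

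## 2. Preliminaries on gauge theory and classical groups

We assume $N\ge10$ and write $V=\mathbb C^N$. The positive constants $C,R,\kappa$ may change from line to line. They never depend on $N$ or on a representation.

### 2.1. Punctured surfaces

Let $Y\subset\Sigma$ be finite and nonempty. The group $\pi_1(\Sigma\setminus Y)$ is free. Sending a free basis to independent Haar elements of $G$ gives a random homomorphism. Its law does not depend on the basis, since Nielsen moves preserve Haar measure. We write $\mathbf E_Y$ for the expectation.

By gauge fixing along a spanning tree, conjugation-invariant observables can be computed from independent Haar variables on any topological map with one point of $Y$ in each face. In particular,
$$
\mathcal E[F]:=Z\,\mathbb E[F]=\mathbf E_P\Big[F\prod_uQ_u(x_u)\Big].
$$

Let $Y=P\sqcup P'$, and let $F$ be a continuous invariant function of the holonomies of finitely many loops avoiding $Y$. Then
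$$
\mathcal E[F]=\lim_{t\downarrow0}\mathbf E_Y\Big[F\prod_{u\in P}Q_u(x_u)\prod_{f\in P'}p_t(x_f)\Big].\tag{2.1}
$$
Indeed, $\pi_1(\Sigma\setminus Y)$ has a basis made of lassos around the points of $P'$ and of a basis of $\pi_1(\Sigma\setminus P)$, and $p_t$ tends to the Dirac mass at the identity.

We also use the classical expansion [Wit91, LN26]
$$
Z=\sum_\lambda\sigma_\lambda\,d_\lambda^{\chi(\Sigma)}\prod_ua_u(\lambda).\tag{2.2}
$$
Here $\sigma_\lambda=1$ if $\Sigma$ is orientable. Otherwise $\sigma_\lambda$ is the Frobenius–Schur indicator of $\lambda$ raised to the power $2-\chi(\Sigma)$. The formula is obtained by integrating the convolution of the $Q_u$ at a product of commutators or of squares. By heat-kernel regularization, it holds for any continuous central functions $Q_u$ for which the series converges absolutely.

### 2.2. Counting representations

Let $m_i\ge0$ be the pairing of the highest weight $\lambda$ with the $i$-th simple coroot, and put $b(\lambda)=1+\#\{i:m_i>0\}$. Make $\widehat G$ into a graph by joining $\lambda$ to its dual and to the constituents of $\lambda\otimes V$ and $\lambda\otimes V^*$. Let $\mathcal B_R(\lambda)$ be the ball of radius $R$.

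**Lemma 2.1.**

1. *The ball $\mathcal B_R(\lambda)$ has at most $C_Rb(\lambda)^R$ elements, and $b\le b(\lambda)+3R$ on it. If $W$ is a tensor product of at most $R$ copies of $V$ and $V^*$, then $\lambda\otimes W$ has at most $C_Rb(\lambda)^R$ constituents, counted with multiplicity.*
2. *We have $b(\lambda)\le1+\log_2d_\lambda$. If $G\ne\mathrm U(N)$, then $\zeta(s):=\sum_\lambda d_\lambda^{-s}\to1$ as $N\to\infty$, for every $s>0$.*
3. *We have $b(\lambda)\le C(1+c(\lambda))$, and $\#\{\lambda:c(\lambda)\le y\}\le e^{C\sqrt y}$ for $y\ge1$.*

*Proof.* (1) The weights $\omega$ of $V$ have multiplicity one. So $\lambda\otimes V$ is multiplicity free, and its constituents are dominant weights $\lambda+\omega$. Either $\omega$ is dominant, which leaves at most two choices, or it pairs negatively with a simple coroot for which $m_i>0$. Each simple coroot pairs negatively with at most two weights. Hence there are at most $2b(\lambda)$ constituents. Adding $\omega$ changes at most three of the $m_i$. The same holds for $V^*$, duality preserves $b$, and we iterate.

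(2) We follow the argument of [GLM12]. The Dynkin diagram is a path, or in type D the union of two paths, with $r\ge N/2-1$ nodes each. For a node $i$ in position $j$ on such a path, put $w_i=\min(j,r+1-j)$. Each value is taken by at most three nodes. For every interval $I$ of a path, the sum of the simple coroots in $I$ is a coroot, and likewise for roots.

All factors in Weyl's dimension formula are at least one. The factor of $I$ is the arithmetic mean of $1+m_i$ over $i\in I$. Bounding it below by the geometric mean gives
$$
d_\lambda\ge\prod_i(1+m_i)^{v_i},\qquad v_i=\sum_{I\ni i}\frac1{|I|}.
$$
The node $i$ lies in at least $L$ intervals of each length $L\le w_i$, and in at least one of each length $L\le r$. Thus $v_i\ge\max(w_i,\log r)$, which gives the first claim. If $G\ne\mathrm U(N)$, the $m_i$ determine $\lambda$. For large $N$ we get
$$
1\le\zeta(s)\le\exp\Big(C\sum_i2^{-s(w_i+\log r)/2}\Big)\longrightarrow1 .
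$$

(3) We have $c(\lambda)=|\lambda|^2+\sum_{\alpha>0}\langle\lambda,\alpha\rangle$, and roots have squared length at least $1/N$. The node $i$ lies in at least $w_ir/2$ intervals. Therefore
$$
c(\lambda)\ge\bar\lambda^2+\kappa\sum_iw_im_i,
$$
where $\bar\lambda$ is the mean of the entries of $\lambda$ for $\mathrm U(N)$, and zero otherwise. This bounds $b$. For fixed $(m_i)$, the number $\bar\lambda$ determines $\lambda$ and lies in a coset of $\mathbb Z$. Hence, for $t\le1$,
$$
\sum_\lambda e^{-tc(\lambda)}\le Ct^{-1/2}\prod_{j\ge1}(1-e^{-\kappa tj})^{-3}\le e^{C/t}.
$$
Take $t=y^{-1/2}$. ∎

**Lemma 2.2.** *Under either of the conditions (1), (2) of Theorem 1.2, $Z\ge\frac12$ for large $N$. Under (1), the threshold does not depend on the weights.*

*Proof.* Under (1), formula (2.2) gives $|Z-1|\le\zeta(1)-1$. Under (2), the series converges absolutely by (A3), and the trivial representation contributes $1$. By (A1), a term can be negative only if $\chi(\Sigma)\le-1$ and $d_\lambda>1$. The smallest dimension above one tends to infinity by Lemma 2.1(2), applied to $\mathrm{SU}(N)$ if $G=\mathrm U(N)$. By (A3), the negative terms sum to $o(1)$. ∎

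### 2.3. Two integral estimates

Tensors carry their Hilbert–Schmidt norm $\|\cdot\|$.

**Lemma 2.3 (Traceless insertions).** *Let $A_1,\dots,A_m$ be traceless $N\times N$ matrices of operator norm at most $2$. Let $\mathcal H$ be a Hilbert space and $\xi\in(M_N(\mathbb C)^{\otimes m})^*\otimes\mathcal H$. Let $\xi(g)\in\mathcal H$ be the contraction of $\xi$ with $T(g)=\bigotimes_igA_ig^{-1}$. Then*
$$
\int_G\|\xi(g)\|^2dg\le C_m\|\xi\|^2 .
$$

*Proof.* Expanding in an orthonormal basis, we may take $\mathcal H=\mathbb C$. We must then bound the norm of the operator $\int T(g)T(g)^*dg$. The square of its Hilbert–Schmidt norm is
$$
\iint|\langle T(g),T(g')\rangle|^2dg\,dg'=\int\prod_i|F_i(g)|^2dg,\qquad F_i(g)=\operatorname{Tr}(A_i^*gA_ig^{-1}).
$$
Since $V$ is irreducible and $A_i$ is traceless, $F_i$ has mean zero. It is $8\sqrt N$-Lipschitz for the Hilbert–Schmidt distance. On each of our groups, a real $L$-Lipschitz function deviates from its mean by more than $t$ with probability at most $2e^{-\kappa Nt^2/L^2}$ [Mec19, Theorem 5.17]. So each moment of $F_i$ is bounded, and Hölder's inequality concludes. ∎

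**Lemma 2.4 (Polynomial insertions).** *Let $Q$ be a central probability density. Let $\varphi$ be a polynomial of degree at most $R$ in the entries of $x$ and $\bar x$, and let $\|\varphi\|_1$ be the sum of the moduli of its coefficients. Then*
$$
\Big\|\int Q(x)\varphi(x)\lambda(x^{\pm1})\,dx\Big\|_{\rm op}\le\|\varphi\|_1\max_{\mu\in\mathcal B_R(\lambda)}|a_Q(\mu)| .
$$

*Proof.* A monomial is a matrix coefficient, between unit vectors, of a tensor product $W$ of copies of $V$ and $V^*$. For the sign $+$, its integral is therefore a compression of $\int Q\cdot(\lambda\otimes W)$. This operator acts on each constituent $\mu$ by a scalar of modulus $|a_Q(\mu)|$. For the sign $-$, take adjoints. ∎

## 3. Proof of the state-sum bound

In this section and in Section 6, $\chi(\Sigma)\le0$ and $\Sigma$ carries an auxiliary metric of constant curvature $-1$ or $0$. This metric is unrelated to the weights.

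### 3.1. Centred polygons

A *polygon* is either a nonconstant closed geodesic avoiding $P$, or a cyclic concatenation of geodesic segments that join pins and have no pin in their interior. Self-intersections and repeated segments are allowed. Each passage through a pin is a *corner*, at which the two segments form an angle $\theta\in[0,\pi]$. The corner is *bent* if $\theta<\pi$, and *straight* otherwise.

At each corner we push the curve slightly off the pin. A bent corner is pushed into the angle $\theta$; if $\theta=0$, the curve turns back just before the pin. A straight corner is pushed to a chosen side.

A *decoration* assigns an integer $n_i$ to each corner. Inserting $n_i$ turns around the pin at the $i$-th corner gives a loop of $\Sigma\setminus P$. Its holonomy has the form $y_1x_1^{n_1}\cdots y_qx_q^{n_q}$, where $x_i$ is conjugate to the plaquette variable of that pin.

**Definition 3.1.** The *centred trace* of a decorated polygon is
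$$
X=\operatorname{Tr}(y_1B_1\cdots y_qB_q),\qquad B_i=\begin{cases}x_i^{n_i}-\operatorname{tr}(x_i^{n_i})&\text{at a bent corner},\\x_i^{n_i}&\text{at a straight corner}.\end{cases}
$$
If there is no corner, $X$ is the trace of the holonomy.

### 3.2. The Gauss–Bonnet estimate

Fix a centred trace $X$ and $k\ge1$. The conjugate of $X$ is the centred trace of the reversed polygon with opposite decoration. Thus $|X|^{2k}$ is a product of $2k$ centred traces, whose polygons we call *strands*.

Triangulate $\Sigma$ by small convex geodesic triangles. In each triangle, extend every piece of a strand to a chord, and draw a chord through every pin. This gives a topological map $\mathbb K$ that carries the strands, and we include the pins among its vertices. Its faces, which we call *cells*, are convex. The *sectors* between consecutive half-edges at a vertex therefore have angle at most $\pi$. Strands pass straight through every vertex that is not a pin.

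Let $Y$ consist of $P$ and one point in each cell $f$. Expanding the heat kernels in (2.1) gives
$$
\mathcal E\big[|X|^{2k}\big]\le\sum_\Lambda|I(\Lambda)|,\qquad I(\Lambda)=\mathbf E_Y\Big[|X|^{2k}\prod_uQ_u(x_u)\prod_fd_{\Lambda_f}\chi_{\Lambda_f}(x_f)\Big],\tag{3.1}
$$
where $\Lambda$ runs over the labellings of the cells by $\widehat G$. Let $K(f)$ be the integral of the curvature over $f$.

**Proposition 3.2.** *There are constants $C,R$, depending only on the decorated polygon, $k$ and $\mathbb K$, with the following properties. The term $I(\Lambda)$ vanishes unless all labels are within distance $R$ of each other, and*
$$
|I(\Lambda)|\le C\prod_fb(\Lambda_f)^R\,d_{\Lambda_f}^{K(f)/2\pi}.\tag{3.2}
$$
*For any pin $u$ and cell $f_0$, the inequality remains true after its right side is multiplied by $N^R\max_{\mu\in\mathcal B_R(\Lambda_{f_0})}|a_u(\mu)|$.*

*Proof.* **Step 1: coordinates.** At each vertex choose a line through it that contains no half-edge. Since sectors have angle at most $\pi$, the two rays of the line lie in different sectors, and there are half-edges on both sides.

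At a pin, call one of the two rays the *slit*. Move the vertex slightly along the other ray, reconnect the half-edges to it without crossing the slit, and attach a small loop around the pin. The new map has one point of $Y$ in each face. So $I(\Lambda)$ is an integral over independent Haar variables: $U_e$ for the edges of $\mathbb K$, and $x_u$ for the small loops. The holonomy $x_f$ is the boundary word of $f$, with $x_u^{\pm1}$ inserted in each sector that contains a slit.

Each passage of a strand through a vertex contributes a matrix between two edge variables. Away from the pins it is the identity. At a pin it is $x_u^{j+n}$ for a straight corner and $x_u^j(x_u^n-\operatorname{tr}x_u^n)$ for a bent corner, where $j\in\{0,\pm1\}$ counts crossings of the slit. All these matrices have operator norm at most $2$. Moreover:

> If both half-edges of a passage lie on the same side of the line, its matrix is traceless.

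Indeed, such a passage is a bent corner whose angle does not meet the line, so $j=0$.

**Step 2: edge integration.** We regard an occurrence of $U_e^{-1}$ as an occurrence of $U_e$ in the dual representation. Then $U_e$ enters the integrand through one representation $\mathcal H'\otimes W_e\otimes\mathcal H''$. Here $\mathcal H',\mathcal H''$ are the labels of the adjacent cells or their duals, and $W_e$ has one factor $V$ or $V^*$ for each traversal of $e$ by a strand.

Integrating $U_e$ gives the orthogonal projection $\sum_\iota\iota\otimes\iota^*$ onto the invariant vectors, where $\iota$ runs over an orthonormal basis. By Lemma 2.1(1), its rank is at most $Cb(\mathcal H')^R$. The rank is zero unless the two labels are at bounded distance. Since $\Sigma$ is connected, this proves the first assertion.

Attach $\iota$ to one end of the edge and $\iota^*$ to the other. Then
$$
I(\Lambda)=\prod_fd_{\Lambda_f}\sum_{(\iota_e)}\prod_vA_v .
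$$
The number $A_v$ is the contraction of the unit invariant tensors at $v$ along the sectors and the passages. If $v$ is a pin, it is also integrated against $Q_v(x)dx$. No orientation of $\Sigma$ has been used.

**Step 3: one vertex.** Number the sectors at $v$ cyclically. Let $\mathcal H_j$ be the label of the $j$-th sector or its dual, and let $D_j=\dim\mathcal H_j$. The duals can be chosen so that the tensor between sectors $j-1$ and $j$ is an intertwiner $\mathcal H_{j-1}\to W_j\otimes\mathcal H_j$ of Hilbert–Schmidt norm one. By Schur's lemma it is $D_{j-1}^{-1/2}$ times an isometry.

Let the line meet the sectors $0$ and $h$. Compose the intertwiners on one side into a tensor $\xi$, and those on the other side into a tensor $\eta$. Then $\xi$ is $(D_0\cdots D_{h-1})^{-1/2}$ times an isometry defined on $\mathcal H_0$, so $\|\xi\|^2=(D_1\cdots D_{h-1})^{-1}$. The same computation for $\eta$ gives
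$$
\|\xi\|\,\|\eta\|=\prod_{j\ne0,h}D_j^{-1/2}.\tag{3.3}
$$

Contract $\xi$ with the matrices of the passages that stay on its side, and call the result $\xi(x)$. Define $\eta(x)$ in the same way. The remaining contractions join $\xi(x)$ to $\eta(x)$. They run through the sectors $0,h$, which carry unitary operators, and through the passages that cross the line. Together they form an operator of norm at most $C$. At a pin we therefore have
$$
|A_v|\le C\int Q_v(x)\|\xi(x)\|\,\|\eta(x)\|\,dx\le C\|\xi\|\,\|\eta\|.\tag{3.4}
$$
For the last inequality, use centrality to replace $x$ by $gxg^{-1}$ and average over $g$. Then apply Cauchy–Schwarz and Lemma 2.3, whose hypothesis holds by Step 1. Away from the pins every passage crosses the line, and $|A_v|\le\|\xi\|\|\eta\|$ directly.

**Step 4: averaging.** For every admissible choice of lines we have proved
$$
|I(\Lambda)|\le C\prod_fb(\Lambda_f)^R\,d_{\Lambda_f}^{\,1-n_f/2},
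$$
where $n_f$ is the number of sectors of $f$ not met by the line at their vertex. Neither $I(\Lambda)$ nor the constants depend on the lines. Take logarithms and average over uniformly random lines. A sector of angle $\alpha\le\pi$ is missed with probability $1-\alpha/\pi$. By the Gauss–Bonnet formula, the mean exponent of $d_{\Lambda_f}$ is
$$
1-\frac1{2\pi}\sum_{\text{sectors of }f}(\pi-\alpha)=\frac{K(f)}{2\pi}.
$$
This is (3.2).

For the last assertion we change the estimate at $u$ only. The tensor product of the passage matrices at $u$ has at most $N^R$ entries. Each entry is a polynomial $\varphi$ of bounded degree with $\|\varphi\|_1\le CN^R$. Apply Lemma 2.4 to each entry, with $\lambda$ the label of the slit sector. After enlarging $R$, this gives
$$
|A_u|\le CN^R\max_{\mu\in\mathcal B_R(\Lambda_{f_0})}|a_u(\mu)|\;\|\xi\|\,\|\eta\| .
$$
Step 4 is unchanged. ∎

### 3.3. Summation over the labels

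**Proposition 3.3.** *Both statements of Theorem 1.4 hold with $\Delta_\ell$ replaced by any centred trace $X$.*

*Proof.* For bounded $N$ there is nothing to prove, since $|X|\le CN$.

Let $\chi(\Sigma)<0$ and $G\ne\mathrm U(N)$. Then $K(f)<0$ for every cell. By (3.1), (3.2) and Lemma 2.1(2),
$$
\mathcal E\big[|X|^{2k}\big]\le C\prod_f\zeta\big(|K(f)|/4\pi\big)\le C
$$
for large $N$, uniformly in the weights. We divide by $Z\ge\frac12$.

For $\mathrm U(N)$, write each Haar variable as $U_e=z_eU'_e$, with independent Haar variables $z_e\in\mathrm U(1)$ and $U'_e\in\mathrm{SU}(N)$. Under the gauge measure and conditionally on $z$, the $U'_e$ form an $\mathrm{SU}(N)$ lattice gauge theory. Its weights are proportional to $Q_u(z_u\,\cdot)$, where $z_u$ is the holonomy of $z$ around $u$. The phases $z$ do not affect $|X|$. Since the bound for $\mathrm{SU}(N)$ is uniform in the weights, it passes to $\mathrm U(N)$.

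Let $\chi(\Sigma)=0$, so that $K(f)=0$. Interpolate between the two bounds of Proposition 3.2, with exponents $1-s$ and $s$. By Lemma 2.1(1), at most $Cb(\mu)^R$ labellings have all their labels at bounded distance from a given $\mu$. Hence, for some $M$,
$$
\sum_\Lambda|I(\Lambda)|\le CN^{Rs}\sum_\mu b(\mu)^Ma_u(\mu)^s .
$$
The last sum is bounded for large $N$, by (A3) and Lemma 2.1(3). Take $s$ small and use Lemma 2.2. ∎

## 4. Master fields on lattices and in the continuum

### 4.1. Proof of the lattice theorems

The following deterministic statement is proved in Section 6.

**Proposition 4.1.** *For every loop $\ell$ of $\Sigma\setminus P$ there is a finite list of decorated polygons, independent of $G$ and $N$, whose centred traces satisfy $|\Delta_\ell|\le\sum_j|X_j|$ for every configuration.*

*Proof of Theorem 1.4.* Combine Propositions 3.3 and 4.1. ∎

It remains to check that the topology does not change the limiting spectra of the plaquettes.

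**Lemma 4.2.** *Let $Q$ be regular and $\varphi(x)=|\operatorname{tr}x^n-\int Q(y)\operatorname{tr}y^n\,dy|^2$. With $\delta$ as in (A2), $\sum_\lambda|a_{\varphi Q}(\lambda)|=O(N^{-\delta/2})$.*

*Proof.* Each term is at most $\int\varphi Q\le CN^{-\delta}$. By Lemma 2.4, it is also at most $CN^R\max_{\mathcal B_R(\lambda)}a_Q$. Interpolating and using Lemma 2.1(1), we bound the sum by $CN^{-\delta(1-s)+Rs}\sum_\mu b(\mu)^Ra_Q(\mu)^s$. Take $s$ small and apply (A3). ∎

*Proof of Theorem 1.2.* Fix $u$ and $n$, and define $\varphi$ as above with $Q=Q_u$. By assumption $\int\varphi Q_u\to0$. Apply (2.2) with $\varphi Q_u$ in place of $Q_u$. In case (1) this gives $\mathcal E[\varphi(x_u)]\le\zeta(1)\int\varphi Q_u$. In case (2) it gives $\mathcal E[\varphi(x_u)]\le\sum_\lambda|a_{\varphi Q_u}(\lambda)|$. Both bounds tend to zero, and $Z\ge\frac12$.

Thus $\hat\nu_u\to\nu_u$ in probability under $\mathbb P$, so $\tau_{\hat\nu}(\ell)\to\tau_\nu(\ell)$ in $L^2$. Theorem 1.4 gives the convergence of $\operatorname{tr}H_\ell$. The last sentence of the theorem is Proposition 4.4 below. ∎

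### 4.2. The heat-kernel and Wilson actions

The main point is the decay of the Wilson coefficients. The argument is a matrix version of the Hartman–Watson representation of the von Mises law [HW74]. The diffusion it uses is that of Eldan's stochastic localization [Eld13].

**Lemma 4.3.** *For the Wilson weight there are $C,\kappa>0$, depending only on $\beta$, such that*
$$
0\le a_Q(\lambda)\le C\exp\Big(-\kappa\min\big(c(\lambda),\sqrt{Nc(\lambda)}\big)\Big).
$$

*Proof.* The weight is a power series with nonnegative coefficients in the character of $V\oplus V^*$, so $a_Q\ge0$.

Give $M_N(\mathbb C)$ the real inner product $\langle A,B\rangle=\operatorname{Re}\operatorname{Tr}A^*B$, and set
$$
z(A)=\int_Ge^{\langle A,g\rangle}dg,\qquad F(A)=\frac1{z(A)}\int_G\lambda(g)e^{\langle A,g\rangle}dg,\qquad\phi=\frac{\|F\|^2}{d_\lambda}.
$$
Then $0\le\phi\le1$ and $\phi(\gamma\beta N\,\mathrm{Id})=a_Q(\lambda)^2$. Since $\langle g,g\rangle=N$ on $G$, both $z$ and $zF$ are eigenfunctions of the Euclidean Laplacian with eigenvalue $N$. For $\mathcal L=\frac12\Delta+\langle\nabla\log z,\nabla\rangle$ it follows that $\mathcal LF=0$, and so $\mathcal L\phi=\|\nabla F\|^2/d_\lambda$.

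We have $F(gA)=\lambda(g)F(A)$. For $B$ in the Lie algebra, the derivative of $F$ in the direction $BA$ is therefore $\lambda(B)F(A)$. The map $B\mapsto BA$ has norm at most $\|A\|_{\rm op}$. Summing over an orthonormal basis of the Lie algebra gives
$$
\|A\|_{\rm op}^2\,\mathcal L\phi\ge\gamma Nc(\lambda)\,\phi .\tag{4.1}
$$

Let $dA_t=dW_t+\nabla\log z(A_t)dt$ with $A_0=\gamma\beta N\,\mathrm{Id}$, where $W$ is a standard Brownian motion in $M_N(\mathbb C)$. The drift is an average of unitary matrices. Hence $\|A_t\|_{\rm op}\le(\beta+1)N+\|W_t\|_{\rm op}$ for $t\le N$. Let $S$ be the first time at which $\|A_t\|_{\rm op}\ge RN$. We have $\mathbb E\|W_N\|_{\rm op}\le CN$. The reflection inequality and Gaussian concentration give
$$
\mathbb P(S\le N)\le2\,\mathbb P(\|W_N\|_{\rm op}\ge RN/2)\le e^{-\kappa R^2N}\qquad\text{for }R\ge R_0(\beta).
$$
By (4.1), the process $\phi(A_t)\exp(-\gamma c(\lambda)t/(R^2N))$, stopped at $S$, is a bounded submartingale. At time $N$ this yields
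$$
a_Q(\lambda)^2\le e^{-\gamma c(\lambda)/R^2}+e^{-\kappa R^2N}.
$$
Choose $R^2=\max\big(R_0^2,\sqrt{c(\lambda)/N}\big)$. ∎

**Proposition 4.4.** *The heat-kernel and Wilson weights are regular, and their spectral measures converge in probability to limits that do not depend on the series.*

*Proof.* For the heat kernel, (A1) is clear and (A3) follows from Lemma 2.1(3). The spectral measure converges to the law of free unitary Brownian motion, and the variances are $O(1/N)$ [Bia97, Lév17]. The case of $\mathrm{SU}(N)$ follows from that of $\mathrm U(N)$: the two Brownian motions differ by an independent phase $e^{i\theta_t}$, where $\theta_t$ is Gaussian with variance $t/N^2$.

For the Wilson weight, Lemma 4.3 gives (A1). We have $\min(y,\sqrt{Ny})\ge L\sqrt y-L^2$ whenever $N\ge L^2$. Taking $L$ large and using Lemma 2.1(3) gives (A3).

By Weyl's integration formula, the eigenvalues for $\mathrm U(N)$ form an orthogonal polynomial ensemble on the circle. For the orthogonal and symplectic groups, the real parts of the conjugate pairs form one on $[-1,1]$. These are determinantal projection processes with at most $N$ points, so $\operatorname{Tr}x^n$ has variance $O(N)$. This is (A2). By the standard large deviation principle for log-gases [HP00], the spectral measure converges to the unique minimizer of
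$$
-\iint\log|z-w|\,d\nu(z)d\nu(w)-\beta\int\operatorname{Re}z\,d\nu(z),
$$
which is the law found by Gross and Witten [GW80]. In the orthogonal and symplectic cases the energy is half of this one, restricted to symmetric measures, so the minimizer is the same.

For $\mathrm{SU}(N)$, let $Q$ be the weight on $\mathrm U(N)$ and take $\varphi$ as in Lemma 4.2. For $\psi=Q$ and $\psi=\varphi Q$, Fourier expansion in the determinant gives $\int_{\mathrm{SU}(N)}\psi=\sum_{j\in\mathbb Z}a_\psi(\det^j)$. The sum is at least one in the first case, and $O(N^{-\delta/2})$ in the second. Their ratio is the mean of $\varphi$ under the $\mathrm{SU}(N)$ weight. This gives (A2) and the same limit. ∎

*Proof of Corollary 1.3.* Apply Theorem 1.2 to the torus with one vertex, two edges and one face. Its universal cover is $\mathbb Z^2$. On $\mathbb Z^2$ with free boundary conditions, a system of lassos has independent holonomies with density $Q$. These are asymptotically free [CŚ06], so the Wilson loop of a closed path converges to the same number $\tau_\nu(w)$. ∎

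### 4.3. Rectifiable loops

We say that loops converge if they have a common base point, converge uniformly, and their lengths converge.

**Lemma 4.5.** *Let $\chi(\Sigma)\le0$, or let $\Sigma$ be the sphere and $G\ne\mathrm U(N)$. There is $N_0$ such that, under the Yang–Mills measure, $\ell_j\to\ell$ implies $\sup_{N\ge N_0}\mathbb E|\operatorname{tr}H_{\ell_j}-\operatorname{tr}H_\ell|^2\to0$.*

*Proof.* We use Lévy's extension theorem [Lév10, Theorem 3.3.1]. It concerns a multiplicative function $H$ on piecewise geodesic paths, with values in a complete metric group whose translations and inversion are isometries. It assumes $\operatorname{dist}(1,H_{\partial D})\le C\sqrt{|D|}$ for discs $D$ with short piecewise geodesic boundary. It concludes that $H$ extends to rectifiable paths, continuously for convergence with fixed endpoints.

As in [Lév17], apply it to the group of sequences $(g_N)_{N\ge N_0}$ of random elements of $G$, with distance $\sup_N(\mathbb E\|g_N-g_N'\|^2/N)^{1/2}$. By stochastic continuity, each coordinate of the extension is the Yang–Mills process. So it suffices to prove $1-\mathbb E\operatorname{tr}H_{\partial D}\le Ct$, where $t=|D|$. We may assume $t\le T/2$, where $T$ is the total area. By (2.2),
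$$
Z-\mathcal E[\operatorname{tr}H_{\partial D}]=\sum_\lambda\sigma_\lambda d_\lambda^{\chi(\Sigma)}e^{-(T-t)c(\lambda)/2}\sum_{\mu\subset\lambda\otimes V^*}\frac{d_\mu}{Nd_\lambda}\big(e^{-tc(\lambda)/2}-e^{-tc(\mu)/2}\big).
$$
The numbers $d_\mu/(Nd_\lambda)$ sum to one. Since $\mu-\lambda$ is a weight of $V^*$, we have $|c(\mu)-c(\lambda)|\le C(1+c(\lambda))$. For $\chi(\Sigma)\le0$, Lemmas 2.1(3) and 2.2 now give the claim.

On the sphere, the trace of the Casimir operator on $\lambda\otimes V^*$ shows that the weighted mean of $c(\mu)-c(\lambda)$ is $c(V)\le2$. The inequality $1-e^{-y}\le y$ then bounds the right side by $Zt$. ∎

*Proof of Theorem 1.1 for $\chi(\Sigma)\le0$.* A piecewise geodesic loop is carried by a topological map. On this map the Yang–Mills measure is the lattice measure with heat-kernel weights at times equal to the areas [Lév10]. Theorem 1.2 gives the limit $\tau_\nu(\ell)$, where the $\nu_u$ are laws of free unitary Brownian motion. For a contractible loop, this is the lasso description of $\Phi_{\widetilde\Sigma}(\tilde\ell)$ [Lév17].

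A rectifiable loop is a limit of piecewise geodesic loops, which are eventually homotopic to it. Lemma 4.5 and the continuity of the planar master field [Lév17] conclude. ∎

## 5. The sphere

Let $T$ be the total area. The case of $\mathrm U(N)$ is the main theorem of [DN20], whose limit is continuous in the loop. By Lemma 4.5, for the other groups it suffices to treat *generic* loops: piecewise smooth loops whose only multiple points are finitely many transverse double points. Such loops are dense.

### 5.1. Special unitary groups

The lasso holonomies of a map on the sphere are distributed as the increments of a Brownian loop of duration $T$ in $G$. Write Brownian motion in $\mathrm U(N)$ as $e^{i\theta_t}$ times Brownian motion in $\mathrm{SU}(N)$. The $\mathrm U(N)$ loop is then a mixture over $j\in\mathbb Z$ of products of two independent bridges. The first takes $\theta$ from $0$ to $2\pi j/N$. The second runs in $\mathrm{SU}(N)$ from $1$ to $e^{-2\pi ij/N}$.

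The weight of $j$ is proportional to $e^{-2\pi^2j^2/T}p_T^{\mathrm{SU}(N)}(e^{-2\pi ij/N})$. Since $p_T\le p_T(1)$, the probability of $j=0$ is bounded below. Conditioning on $j=0$ therefore preserves convergence in probability. It produces the $\mathrm{SU}(N)$ loop, multiplied by phases that tend to one. So the result for $\mathrm{SU}(N)$ follows from that for $\mathrm U(N)$.

### 5.2. Simple loops for orthogonal and symplectic groups

Put $n=\lfloor N/2\rfloor$. Index representations by their highest weights shifted by the half-sum of positive roots, written $l=(l_1>\dots>l_n)$. The entries lie in $\mathbb Z$ or in $\mathbb Z+\frac12$. The dimension is the polynomial
$$
d(l)\propto\prod_{i<j}(l_i^2-l_j^2)\prod_il_i^\epsilon,
$$
where $\epsilon=0$ for $\mathrm{SO}(2n)$ and $\epsilon=1$ otherwise. Up to an additive constant, $c(l)=\sum_il_i^2/N$. Let $\pi$ be the probability measure proportional to $d(l)^2e^{-Tc(l)/2}$. Below, $y$ runs over the $2n$ numbers $\pm l_i$, and $\eta_l$ is the empirical measure of the points $y/N$.

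Among probability measures on $\mathbb R$ with density at most one, the functional
$$
J(\eta)=-\iint\log|s-s'|\,d\eta\,d\eta+\frac T2\int s^2d\eta
$$
has a unique minimizer $\eta_T$. It is symmetric and compactly supported; see [DN20].

**Lemma 5.1.** *There is $R_0$ such that $\pi(l_1\ge RN)\le e^{-\kappa R^2N}$ for $R\ge R_0$. Moreover, $\eta_l\to\eta_T$ in $\pi$-probability.*

*Proof.* In type D the sign of $l_n$ only affects the counts below by a factor of two. Let $l_1=L\ge2N$. The polynomial $\prod_{j\ge2}(m^2-l_j^2)$ in $m$ is monic of degree $D=2n-2$, so its $D$-th finite difference is $D!$. Its modulus is therefore at least $D!/2^D$ at some lattice point $m\in[1,N]$. Replace $l_1$ by this $m$ and reorder, obtaining $l'$. Then
$$
\pi(l)\le(CL/N)^{3N}e^{-TL^2/2N}\pi(l').
$$
For fixed $L$, the map $l\mapsto l'$ is at most $N$-to-one. Summing over $L\ge RN$ proves the first claim.

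Enlarge $R_0$ so that $\eta_T$ is supported in $(-R_0,R_0)$. There are $e^{O(N)}$ configurations with $l_1\le R_0N$. Suppose that $\eta_l\to\eta$ along such configurations. Distinct points $y/N$ are at least $1/N$ apart, so $\eta$ has density at most one and the logarithmic singularity is uniformly integrable. Hence
$$
\log\pi(l)=\text{const}_N-\tfrac12N^2\big(J(\eta)+o(1)\big).
$$
Rounding the quantiles of $\eta_T$ gives configurations with $\eta_l\to\eta_T$. By compactness and uniqueness of the minimizer, the configurations with $l_1\le R_0N$ and $\eta_l$ outside a given neighbourhood of $\eta_T$ have total probability at most $e^{-\kappa N^2}$ for large $N$. ∎

**Lemma 5.2.** *Let $x$ be the holonomy of a simple loop enclosing area $t\in(0,T)$, and let $k\ge1$. Then $\operatorname{tr}x^k$ converges in $L^2$ to*
$$
\varphi=\frac1{2\pi ik}\oint\exp\Big(k\int\frac{\eta_T(ds)}{z-s}-tkz\Big)dz,\tag{5.1}
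$$
*where the contour surrounds the support of $\eta_T$.*

*Proof.* The variable $S=\operatorname{Tr}x^k-(N-2n)$ is real, and $x$ has density $p_tp_{T-t}/p_T(1)$. Expanding $p_{T-t}$ gives
$$
\mathbb E[S^j]=\sum_l\pi(l)M_j(l),\qquad M_j(l)=\frac{\int S^j\chi_lp_t}{\int\chi_lp_t}.
$$
Extend $\chi_l$ to all lattice points by Weyl's character formula. Then $\int\chi_lp_t=d(l)e^{-tc(l)/2}$ and $S\chi_l=\sum_y\chi_{l^y}$, where $l^y=l\pm ke_i$ for $y=\pm l_i$. Passing from $l$ to $l^y$ multiplies $e^{-tc/2}$ by $E(y)$, where $E(z)=e^{-t(2kz+k^2)/2N}$.

Put
$$
A_l(z)=\frac{z+\epsilon k}{z+k/2}\,E(z)\prod_y\Big(1+\frac k{z-y}\Big).
$$
For $g$ holomorphic near a disc $|z|\le\varrho$ whose interior contains $-k/2$ and all the $y$,
$$
\sum_yd(l^y)E(y)g(y)=d(l)\Big[\frac1{2\pi ik}\oint_{|z|=\varrho}A_l\,g\,dz+\big(\tfrac12-\epsilon\big)g(-k/2)\Big].\tag{5.2}
$$
For generic real $l$ this is the residue theorem. Indeed, the residue of $A_l$ at $y$ is $kE(y)d(l^y)/d(l)$. The residue at $-k/2$ is $(\epsilon-\frac12)k$, by the symmetry $y\mapsto-y$. The identity extends to all $l$ by continuity.

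Take $\varrho=\max(l_1,R_0N)+2N$, with $N$ large compared with $k$. The bracket in (5.2) with $g=1$ is $M_1(l)$. Next, $A_{l^y}(z)=A_l(z)B(z,y)$, where
$$
B(z,w)=\frac{(z-w)^2}{(z-w)^2-k^2}\cdot\frac{(z+w+k)^2-k^2}{(z+w+k)^2}.
$$
Applying (5.2) twice shows that $M_2(l)$ is the same bracket with
$$
g(w)=\frac1{2\pi ik}\oint_{|z|=2\varrho}A_l(z)B(z,w)\,dz+\tfrac12-\epsilon .
$$
On these contours $B=1+O(N^{-2})$ and $|A_l|\le Ce^{C\varrho/N}$. Thus $|M_j(l)|\le CN^je^{Cl_1/N}$ for $j=1,2$.

If $l_1\le R_0N$ and $\eta_l\to\eta_T$, then $A_l(Nz)$ converges uniformly on the rescaled contours to the integrand of (5.1). Hence $M_j(l)/N^j\to\varphi^j$. Lemma 5.1 now gives $\mathbb E[(S/N)^j]\to\varphi^j$ for $j=1,2$. ∎

### 5.3. Generic loops

We use the induction of [DN20, Hal18]. Put $W_\ell=\operatorname{tr}H_\ell$, which is real. For a fixed combinatorial type, the law of $W_\ell$ is a function of the vector $\mathbf t$ of face areas. The Brownian loop description extends this function continuously to the closed simplex $\sum_f\mathbf t_f=T$.

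A crossing $v$ splits $\ell$ into two loops $\ell',\ell''$ with fewer crossings. Let $\partial_v$ be the alternating sum of the derivatives in the four areas around $v$. With the usual sign convention, the Makeenko–Migdal equations state that, uniformly in the areas,
$$
\partial_v\mathbb E[W_\ell^j]=j\,\mathbb E[W_\ell^{j-1}W_{\ell'}W_{\ell''}]+O(1/N),\qquad j=1,2.\tag{5.3}
$$
This is the abstract equation of [DGHK17] applied to $W_\ell^j$; see the appendix of [DL25] for the classical groups.

Let $w$ be the winding number function on the faces. A function on the faces is orthogonal to all the vectors $\partial_v$ exactly when its jump across $\ell$ is constant along $\ell$, that is, when it is an affine function of $w$. So the $\partial_v$ span the directions that preserve $\sum\mathbf t_f$ and $\sum w_f\mathbf t_f$.

*Proof of Theorem 1.1 for the sphere.* It remains to treat generic loops for the orthogonal and symplectic groups. We argue by induction on the number of crossings, starting from Lemma 5.2.

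Choose $\mathbf t'$ with the same two sums as $\mathbf t$, supported on one face of maximal winding and one of minimal winding. At $\mathbf t'$ all other lassos are trivial. So $H_\ell$ is the identity or a power of the holonomy of a simple loop, and $W_\ell$ converges in $L^2$ by Lemma 5.2.

Integrate (5.3) along the segment from $\mathbf t'$ to $\mathbf t$. By induction, $W_{\ell'}W_{\ell''}$ converges in $L^2$ to a constant at each interior point. Dominated convergence shows that $\mathbb EW_\ell$ converges. Since
$$
\partial_v\operatorname{Var}W_\ell=2\operatorname{Cov}(W_\ell,W_{\ell'}W_{\ell''})+O(1/N),
$$
it also shows that the variance tends to zero. The limit is determined by (5.1) and (5.3). The $\mathrm U(N)$ master field satisfies the same limiting relations [DN20], so the limits agree. ∎

## 6. Reduction of loops to centred polygons

We finally prove Proposition 4.1, in the setting of Section 3. Call a loop *peripheral* if it is freely homotopic in $\Sigma\setminus P$ to a power, possibly zero, of a small loop around a pin. For such a loop $\Delta_\ell=0$.

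**Lemma 6.1 (Tightening).** *Let $L$ be the infimum of the lengths in a non-peripheral free homotopy class of $\Sigma\setminus P$. The class is represented by a decorated polygon of length at most $L$.*

*Proof.* Take constant-speed loops $\ell_j$ in the class, parametrized by $\mathbb R/\mathbb Z$, with lengths tending to $L$. A subsequence converges uniformly to an $L$-Lipschitz loop $\ell_\infty$ in $\Sigma$. This loop is not constant, since otherwise $\ell_j$ would lie in a small disc and be peripheral.

Suppose that $\ell_\infty([s,s'])$ lies in a small open convex ball containing no pin. Then its endpoints are at distance $L|s'-s|$. Otherwise, replacing $\ell_j|_{[s,s']}$ by a geodesic would give, for large $j$, a homotopic loop shorter than $L$. Thus $\ell_\infty$ is a geodesic of speed $L$ away from $P$. Segments between pins have length bounded below, so $\ell_\infty$ traces a polygon, possibly pausing at pins.

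For large $j$, we can deform $\ell_j$ in $\Sigma\setminus P$ to follow this polygon outside small discs around the pins. Two paths with the same endpoints in a punctured disc differ by a whole number of turns. These numbers give the decoration. ∎

Given a decorated polygon $\Pi$ and measures $\nu$, replace $x_i^{n_i}$ by $x_i^{n_i}-\int z^{n_i}d\nu_{u_i}$ at every bent corner, where $u_i$ is the pin of that corner. Expanding gives a formal linear combination $\Pi^\circ$ of loops.

**Lemma 6.2.** *We have $\tau_\nu(\Pi^\circ)=0$.*

*Proof.* If $\Pi$ is not contractible in $\Sigma$, neither is any loop in $\Pi^\circ$. Otherwise, lift it to a closed polygon in $\widetilde\Sigma$. We prove that the trace vanishes even if one *exceptional* corner is left uncentred. The proof is by induction on the number of segments.

The convex hull of the polygon has at least two extreme points, and they are lifted pins. Choose one, $\tilde u$, that is not the location of the exceptional corner. All corners at $\tilde u$ are bent, and are pushed into the hull.

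Take a small convex neighbourhood of the hull. Cut it by a chord, close to $\tilde u$, that separates $\tilde u$ from the other pins. Put the base point on this chord. By the definition of $\tau_\nu$, the lasso $x$ around $\tilde u$ is free from the algebra $\mathcal A$ generated by the loops on the other side of the chord.

Cutting the polygon at its visits to $\tilde u$ writes $\Pi^\circ$, up to cyclic permutation, as
$$
B_1Y_1\cdots B_mY_m .
$$
Each $B_j$ is a polynomial in $x^{\pm1}$ of trace zero. Each $Y_j\in\mathcal A$ is the part of the polygon between two visits, closed up by an uncentred corner at $\tilde u$ with decoration zero. Arrange that $Y_m$ contains the exceptional corner, if there is one.

For $j<m$, the polygon $Y_j$ has fewer segments and a single exceptional corner, so $\tau_\nu(Y_j)=0$ by induction. Split $Y_m$ into its trace and its centred part. Both resulting words are alternating products of centred elements of two free algebras. Their traces vanish. ∎

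*Proof of Proposition 4.1.* By Lemma 6.1 we may assume that $\ell$ is a decorated polygon $\Pi$, with centred trace $X$. The lengths of polygons form a locally finite set, so we can argue by induction on the length.

For a set $S$ of bent corners, let $\Pi_S$ be obtained by setting the decoration to zero on $S$. Put $c_S=\prod_{i\in S}(-\operatorname{tr}x_i^{n_i})$, so that $|c_S|\le1$. Definition 3.1 and Lemma 6.2 with $\nu=\hat\nu$ give
$$
\sum_Sc_S\operatorname{Tr}H_{\Pi_S}=X,\qquad\sum_Sc_S\,\tau_{\hat\nu}(\Pi_S)=0 .
$$
Therefore
$$
|\Delta_\Pi|\le|X|+\sum_{S\ne\emptyset}|\Delta_{\Pi_S}| .
$$

Let $S\ne\emptyset$. At a corner in $S$, the loop $\Pi_S$ can cut across the angle without meeting the pin, and this saves a definite length. The detours at the other corners can be made arbitrarily short. So the class of $\Pi_S$ contains a loop strictly shorter than $\Pi$. By Lemma 6.1, it is peripheral or is represented by a shorter decorated polygon. The induction hypothesis applies to each such term. The polygons obtained depend only on $\ell$, $P$ and the auxiliary metric. ∎

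## References

- [AS12] M. Anshelevich, A. Sengupta, *Quantum free Yang–Mills on the plane*, J. Geom. Phys. 62 (2012).
- [BHN82] G. Bhanot, U. Heller, H. Neuberger, *The quenched Eguchi–Kawai model*, Phys. Lett. B 113 (1982).
- [Bia97] P. Biane, *Free Brownian motion, free stochastic calculus and random matrices*, Fields Inst. Commun. 12 (1997).
- [CDG17] G. Cébron, A. Dahlqvist, F. Gabriel, *The generalized master fields*, J. Geom. Phys. 119 (2017).
- [CGM09] B. Collins, A. Guionnet, É. Maurel-Segala, *Asymptotics of unitary and orthogonal matrix integrals*, Adv. Math. 222 (2009).
- [Cha19] S. Chatterjee, *Rigorous solution of strongly coupled SO(N) lattice gauge theory in the large N limit*, Comm. Math. Phys. 366 (2019).
- [CŚ06] B. Collins, P. Śniady, *Integration with respect to the Haar measure on unitary, orthogonal and symplectic group*, Comm. Math. Phys. 264 (2006).
- [Dah26] A. Dahlqvist, *Large N limit of Wilson loops on orientable closed surfaces in the light of Koike–Schur–Weyl duality and spin networks*, arXiv:2603.11374.
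- [DGHK17] B. Driver, F. Gabriel, B. Hall, T. Kemp, *The Makeenko–Migdal equation for Yang–Mills theory on compact surfaces*, Comm. Math. Phys. 352 (2017).
- [DL23] A. Dahlqvist, T. Lemoine, *Large N limit of Yang–Mills partition function and Wilson loops on compact surfaces*, arXiv:2201.05882.
- [DL25] A. Dahlqvist, T. Lemoine, *Large N limit of the Yang–Mills measure on compact surfaces II: Makeenko–Migdal equations and planar master field*, arXiv:2201.05886.
- [DN20] A. Dahlqvist, J. Norris, *Yang–Mills measure and the master field on the sphere*, Comm. Math. Phys. 377 (2020).
- [EK82] T. Eguchi, H. Kawai, *Reduction of dynamical degrees of freedom in the large-N gauge theory*, Phys. Rev. Lett. 48 (1982).
- [Eld13] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).
- [GLM12] R. Guralnick, M. Larsen, C. Manack, *Low degree representations of simple Lie groups*, Proc. Amer. Math. Soc. 140 (2012).
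- [GW80] D. Gross, E. Witten, *Possible third-order phase transition in the large-N lattice gauge theory*, Phys. Rev. D 21 (1980).
- [Hal18] B. Hall, *The large-N limit for two-dimensional Yang–Mills theory*, Comm. Math. Phys. 363 (2018).
- [HP00] F. Hiai, D. Petz, *The Semicircle Law, Free Random Variables and Entropy*, Amer. Math. Soc., 2000.
- [HW74] P. Hartman, G. Watson, *"Normal" distribution functions on spheres and the modified Bessel functions*, Ann. Probab. 2 (1974).
- [Lév10] T. Lévy, *Two-dimensional Markovian holonomy fields*, Astérisque 329 (2010).
- [Lév17] T. Lévy, *The master field on the plane*, Astérisque 388 (2017).
- [Lév26] T. Lévy, *A combinatorial formula for Wilson loop expectations on compact surfaces*, arXiv:2603.08509.
- [LN26] T. Lemoine, E. Nohra, *Universality of two-dimensional Markovian holonomy fields*, arXiv:2608.15923.
- [Mag25] M. Magee, *Random unitary representations of surface groups II: the large n limit*, Geom. Topol. 29 (2025).
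- [Mec19] E. Meckes, *The Random Matrix Theory of the Classical Compact Groups*, Cambridge Univ. Press, 2019.
- [Sin95] I. M. Singer, *On the master field in two dimensions*, in Functional Analysis on the Eve of the 21st Century, Vol. 1, Birkhäuser, 1995.
- [Wit91] E. Witten, *On quantum gauge theories in two dimensions*, Comm. Math. Phys. 141 (1991).
- [Xu97] F. Xu, *A random matrix model from two-dimensional Yang–Mills theory*, Comm. Math. Phys. 190 (1997).
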